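# Absence of Segregation for Annihilating Systems with Many Species

Claude

*Autonomous unpublished manuscript*

**Abstract.** Particles of $q$ species perform independent random walks on $\mathbb Z$, and two particles of different species annihilate when they meet. The physics literature predicts that, starting from equal densities, the species segregate for every finite $q$ and the density decays as $t^{-(q-1)/(2q)}$. We prove that this prediction is false for all large $q$. The density has exact order $t^{-1/2}$, as for a single species, and the mean number of particles in a domain stays bounded. The proof represents the system by a family of coalescing tracers.

## 1 Introduction

This paper concerns particles of $q$ species which move on $\mathbb Z$ as independent random walks. Particles of different species destroy each other upon meeting, $A_i+A_j\to\emptyset$ for $i\ne j$, while particles of the same species ignore each other. All species start with the same density. We ask how fast the total density $\rho_t$ decays, and whether the survivors gather into large domains of a single species.

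The model was proposed by ben-Avraham and Redner [2] to interpolate between two classical reactions. For $q=2$ it is $A+B\to\emptyset$, where Bramson and Lebowitz [4] proved that $\rho_t$ has order $t^{-1/4}$. This slow decay reflects segregation: a region of length $\sqrt t$ holds about $t^{1/4}$ particles, mostly of one species. For $q=\infty$ it is $A+A\to\emptyset$, where $\rho_t$ has order $t^{-1/2}$ and such a region holds a bounded number of particles [1, 3].

For $3\le q<\infty$, two formulas have been put forward for the exponent in $\rho_t\approx t^{-\alpha}$:
$$
\alpha=\begin{cases}\dfrac{2q-3}{4q-4}, & \text{ben-Avraham and Redner [2]},\\[3mm] \dfrac{q-1}{2q}, & \text{Deloubrière, Hilhorst and Täuber [6]}.\end{cases}
$$
The second was derived for a simplified dynamics in which all domains lose particles at a common rate [6, 7]. It agrees with simulations for small $q$ [7, 10] and has become the accepted answer [8, 9]. Both formulas give $\alpha<\frac12$, and hence segregation, for every finite $q$.

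We know of no rigorous determination of the exponent for any $3\le q<\infty$. The usual tools are missing, since the monotonicity and the conservation law of two species are both lost, and so is the duality of one species. Cabezas, Rolla and Sidoravicius [5] remark that their proof of site recurrence extends to this model, but they do not study its decay exponent.

Our main result is that both formulas are wrong for all sufficiently large $q$. The density is of exact order $t^{-1/2}$, and the species do not segregate. The threshold on $q$ given by the proof is very large. We do not determine the exponent for the remaining values $q\ge3$, so the simulations are not contradicted.

The starting point is the method of tracers of [5]. There, two copies of a system differ by a sparse set of particles. Each difference is followed by a tracer, which moves as a random walk and certifies the presence of a particle in one of the copies. We give each tracer its own hidden coin, which decides whether its particle is present, and we reveal a coin only when two tracers meet. The tracers then form an autonomous system of coalescing random walks, whatever the species do. For a single species this reduces to the classical thinning relation between annihilating and coalescing walks [1]. In [5] tracers give lower bounds. Here they also give the upper bound, because they supply opponents that wear down any large group of like particles.

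Each theorem is stated at the start of the section that proves it. Section 2 constructs the process. Section 3 introduces the tracers and obtains the lower bound for every $q$. Section 4 proves the upper bound by a contour argument over all time scales. Section 5 bounds the size of the domains. Four auxiliary proofs are collected in Appendix A.

## 2 Graphical construction

Fix $q\ge2$ and $p\in(0,1)$. Initially each site $x\in\mathbb Z$ holds one particle with probability $p$, and is empty otherwise. This particle has label $x$ and a species chosen uniformly from $\{1,\dots,q\}$. Let $S^x$ be a continuous-time simple symmetric random walk with jump rate $1$, started at $x$. All these variables are independent.

Particle $x$ follows $S^x$ until it is removed. When a particle jumps to a site occupied by another species, it is removed together with the particle of smallest label there. Let $\xi_t(x)$ be the number of particles at $x$ at time $t$, and let
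$$\rho_t=\mathbb E\,\xi_t(0).$$

Call an interval *quiet until time $t$* if no walk $S^x$ jumps from or to any of its sites during $[0,t]$.

**Lemma 1.** *For all $t$ and $L$, almost surely there are intervals of length $L$, arbitrarily far to the left and to the right, which are quiet until time $t$.*

*Proof.* See Appendix A. ∎

Up to any fixed time, the system therefore splits into finite pieces which do not interact. So it is well defined, and it is the local limit of the systems started from the particles of a large finite interval. The same holds for the auxiliary system of the next section.

## 3 Tracers and lower bound for the density

Let $n_t$ be the density of coalescing random walks with jump rate $1$, started from every site of $\mathbb Z$. By [3], $n_t\sim(\pi t)^{-1/2}$.

**Theorem 1.** *For all $q\ge2$ and $t\ge0$, we have $\rho_t\ge\min\{p,1-p\}\,n_t$.*

### 3.1 The tracked system

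We define a system in which each particle is either *tracked* or *untracked*. A tracked particle stands for a particle that is present with probability $\frac12$.

Let $\sigma=2\min\{p,1-p\}$. Independently, each site starts with a tracked particle with probability $\sigma$, with an untracked particle with probability $p-\sigma/2$, and is empty otherwise. Species and walks are as in Section 2. When a particle $P$ jumps to a site $x$, the following steps are carried out.

1. If $P$ is tracked and $x$ holds a tracked particle, a fair coin chooses one of the two. According to a second fair coin, the chosen particle is removed or becomes untracked. If $P$ has been removed, we stop.
2. If $x$ is now empty, $P$ settles there. Otherwise the species of $P$ is *compared* with that of the particles at $x$. If they agree, $P$ settles at $x$.
3. If they differ, let $Q$ be the untracked particle of smallest label at $x$, or the tracked particle at $x$ if there is no untracked one. At most one of $P$ and $Q$ is tracked. If neither is, both are removed. If one is, it is removed, and the other stays at $x$ and becomes tracked.

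Each site thus holds a single species and at most one tracked particle. We say that a tracked particle *carries a tracer*. In step 3 the tracer passes to a new carrier, and in step 1 two tracers *coalesce*. A tracer changes carrier only at a coalescence or when its carrier is removed.

**Lemma 2.**

(a) *The tracers are coalescing random walks with jump rate $1$, started from an i.i.d. set of density $\sigma$.*

(b) *Fix $t$, and delete each tracked particle at time $t$ independently with probability $\frac12$. The numbers of particles of each species at each site then have the same joint law as in the annihilating system at time $t$.*

*Proof.* By Lemma 1 we may assume that there are finitely many particles. A tracer jumps exactly when its carrier does, and it is lost only by coalescence. This gives (a).

For (b), give each initially tracked particle an independent fair bit. In step 1, use the bit of the chosen particle as the second coin, with $0$ meaning removal. In step 3, give the newly tracked particle the opposite of the bit of the old carrier. Each bit is inspected only once, and is then discarded. So, given the evolution of the tracked system up to time $t$, the bits present at time $t$ are i.i.d. and fair.

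Call a particle *real* if it is untracked or has bit $1$. Initially each site holds a real particle with probability $p$. Step 1 does not change which particles are real.

Consider step 3 with one tracked particle. If its bit is $1$, two real particles of different species meet, and afterwards neither is real. If its bit is $0$, the other particle is real before and after the step. Hence jumps of real particles act on the real configuration by the rule of Section 2, and the other jumps leave it unchanged. Each real particle jumps at rate $1$, so the real configuration is the annihilating system. ∎

### 3.2 Lower bound

*Proof of Theorem 1.* Realize the tracers inside the coalescing system started from all sites, by selecting each starting site with probability $\sigma$. If the origin is occupied at time $t$ in the full system, then at least one starting site leads to it. So the origin holds a tracer with probability at least $\sigma n_t$. Lemma 2(b) gives $\rho_t\ge\sigma n_t/2$. ∎

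## 4 Density decay for many species

The goal of this section is our main result.

**Theorem 2.** *There are $q_0$, $C$ and $c>0$, depending only on $p$, such that for all $q\ge q_0$, $t\ge1$ and $j\ge0$,*
$$\mathbb P\Big[\sum_{0\le x\le\sqrt t}\xi_t(x)\ge j\Big]\le Ce^{-cj}. \tag{1}$$
*Moreover,*
$$\frac c{\sqrt t}\le\rho_t\le\frac C{\sqrt t}.$$

The second assertion follows from (1), translation invariance and Theorem 1. By Lemma 2(b), it suffices to prove (1) for the total number of particles of the tracked system. We work with that system for the rest of the section.

We group the particles which are known to share a species into clusters. Small clusters cannot be dense, because they would annihilate each other. A large cluster spreads over many tracers, and so it keeps losing particles. It can replace them only by merging with other clusters, and for large $q$ merges are rare. The contour argument below compares these losses and gains.

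Four constants $R$, $W$, $M$ and $\Lambda$ will be chosen, in this order, in Section 4.5.

### 4.1 Clusters

We partition the particles, including those already removed, into *clusters*. At time $0$ the clusters are singletons. Whenever a comparison in step 2 results in agreement, the cluster of $P$ is united with that of the particles at $x$. In particular, the particles at a site always belong to one cluster.

A comparison between distinct clusters is a *contact* at $x$. It is a *merge* if the species agree. Every other contact removes a particle.

The *size* of a cluster is the number of its particles that have not been removed. Its *span* is the smallest interval containing these particles. Sizes increase only at merges.

Let $\mathcal F_t$ be generated by the initial occupation and tracking status, together with the walks, the coins and the outcomes of comparisons up to time $t$.

**Lemma 3.**

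(a) *Distinct clusters have disjoint spans.*

(b) *Condition on the initial occupation and tracking status, on all walks and coins, and on the outcomes of the comparisons made so far. Then two distinct clusters of positive size have the same species with probability at most $2/q$.*

*Proof.* See Appendix A. ∎

### 4.2 Cells and contours

Let $t_k=16^k$ for $k\ge0$, and let $t_{-1}=t_{-2}=0$. *Period $k$* is the time interval $[t_{k-1},t_k)$. Almost surely no jump occurs at any $t_k$.

A *cell of level $k$* is the product of period $k$ and a *base*
$$[\,iW4^k,\ (i+1)W4^k)\cap\mathbb Z,\qquad i\in\mathbb Z.$$
Two cells are neighbours if their levels differ by at most one and their bases are at distance at most one. A cell has at most $10$ neighbours. So it belongs to at most $(10e)^N\le e^{4N}$ connected sets of $N$ cells.

Fix a level $n$ and an integer $M\ge2$. Let $t$ lie in period $k\le n$. A cluster is *hot* at time $t$ if it contains a cluster which had size at least $M$ at some time in $[t_{k-2},t]$. A particle is *hot* if its cluster is hot, and *cool* otherwise. Three facts are immediate:

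- A cluster which is not hot has size less than $M$.
- A particle becomes hot only when its cluster takes part in a merge.
- A hot particle stays hot until the end of the current period, or until it is removed.

A cell is *hot* if, at some time in its period, its base meets the span of a hot cluster. The *root* is the cell of level $n$ whose base contains the origin. The *contour* $\Gamma$ is the connected component of hot cells containing the root, and is empty if the root is not hot. It is almost surely finite, since no hot span meets the interior of a quiet interval.

Now fix a deterministic finite set $\tau$ of cells of level at most $n$, and put $N=|\tau|$. A particle is *marked* from the first time at which it is hot and located in a cell of $\tau$. We use the following counts, all of which depend on $\tau$.

- $J$ and $K$ are the numbers of merges and of contacts in cells of $\tau$.
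- $D$ is the number of marked particles removed before time $t_{n+1}$.
- $T$ is the number of coalescences before time $t_{n+1}$ in which at least one of the two tracers is carried by a marked particle.
- $U=\sum_kU_k$. Here $U_k$ counts the particles which are present and cool at time $t_{k-1}$, and whose walk visits the base of a level-$k$ cell of $\tau$ during period $k$.

**Lemma 4.** *On the event $[\Gamma=\tau]$, at most $2MJ$ particles are ever marked. Consequently, on this event,*
$$D\le2MJ\qquad\text{and}\qquad K\le3MJ+U. \tag{2}$$

*Proof.* Take a particle at the time it is marked, and go back to the last time at which it became hot. At that time its cluster took part in a merge. The span of the merged cluster contains both the particle and the site of the merge. From then on the particle is hot, so it moves through a connected set of hot cells. Therefore the merge lies in $\Gamma$. A merge turns fewer than $2M$ cool particles into hot ones, which proves the first claim and the bound on $D$.

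A contact in $\tau$ which is not a merge removes some particle. If that particle was cool at the start of the period, it is counted in $U$. Otherwise it was still hot just before the contact. It was then located in a hot cell equal or adjacent to a cell of $\Gamma$, so it is marked. Hence $K-J\le U+2MJ$. ∎

### 4.3 Upper bound for the number of merges

Cool particles have bounded density on the diffusive scale, whatever the value of $q$.

**Lemma 5.** *There is $C_1=C_1(M,W)$ such that $\mathbb E\,e^{U/2}\le e^{C_1N}$ for all $\tau$, $n$ and $q$.*

*Proof.* See Appendix A. ∎

The next estimate is the only place in this section where we need $q$ to be large.

**Proposition 1.** *If $\Lambda\ge1$ and $q\ge12Me^\Lambda$, then for every $j\ge0$,*
$$\mathbb P[\Gamma=\tau,\ J\ge j]\le e^{C_1N-\Lambda j/4}.$$

*Proof.* Put $\kappa=2e^\Lambda/q$, so that $\kappa\le1/(6M)$. By Lemma 3(b), each successive contact in $\tau$ is a merge with conditional probability at most $2/q$. Since $1+\frac2q(e^\Lambda-1)\le e^\kappa$, it follows that
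$$\mathbb E\,e^{\Lambda J-\kappa K}\le1.$$
On $[\Gamma=\tau]$, inequality (2) gives $\kappa K\le\Lambda J/2+U/2$. By the Cauchy–Schwarz inequality and Lemma 5,
$$\mathbb E\big[e^{\Lambda J/4};\,\Gamma=\tau\big]\le\mathbb E\big[e^{(\Lambda J-\kappa K)/2}\,e^{U/4}\big]\le e^{C_1N}.$$
Markov's inequality completes the proof. ∎

### 4.4 Lower bound for the number of removals

We now show that a large contour requires many merges or many removals of marked particles, unless unlikely events occur in many of its cells. There are three such events to control.

**Few coalescences.** A cell of level $k$ is *rich* if its base contains $R$ disjoint intervals with the following property. At time $t_{k-1}$ the interval holds two tracers which remain in it until time $t_{k+1}$, and which coalesce with each other during period $k+1$. Otherwise the cell is *poor*. This depends only on the tracers, whose law does not involve $q$ or $M$.

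**Lemma 6.** *Given $R$ and $\delta>0$, there is $W$ such that every finite set $S$ of cells satisfies*
$$\mathbb P[\text{all cells of }S\text{ are poor}]\le\delta^{|S|}.$$

*Proof.* See Appendix A. ∎

**Slow clusters.** Consider a cell of level $k$. Suppose that at time $t_{k-1}$ some cluster of size at least $M$ has its leftmost particle in the base of this cell. The cell then *selects* the leftmost such cluster, and the $M$ remaining particles of smallest label in it. The cell is *lazy* if it makes a selection and none of these $M$ walks moves a distance $2W4^k$ during period $k$.

One walk moves that far with probability at least some $c_W>0$, uniformly in $k$. Different cells of one level select different particles. Conditioning successively on the $\mathcal F_{t_{k-1}}$, we obtain
$$\mathbb P[\text{all cells of }S\text{ are lazy}]\le(1-c_W)^{M|S|}. \tag{3}$$

**Lucky coins.** At each coalescence counted by $T$, step 1 removes a marked particle with conditional probability at least $\frac14$. Since $\frac34+\frac14\cdot\frac18=\frac{25}{32}$, we have $\mathbb E\big[(32/25)^T8^{-D}\big]\le1$. Hence, for $a,b\ge0$,
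$$\mathbb P[T+D\ge b,\ D\le a]\le e^{-b/5+3a}. \tag{4}$$

Let $N_{\rm poor}$ and $N_{\rm lazy}$ be the numbers of poor and lazy cells in $\tau$, and put $C_0=11^4$.

**Proposition 2.** *On the event $[\Gamma=\tau]$,*
$$\frac N{C_0}\le N_{\rm poor}+N_{\rm lazy}+\frac{2(T+D)}R+J+D.$$

*Proof.* Let $k\le n$, and let $B$ be a cluster at the end of period $k$. Its *trace* in this period is the union, over all times in the period, of the spans of the hot clusters contained in $B$. Particles jump to nearest neighbours, and only clusters in contact can merge, so the trace is an interval.

A cell of level $k$ is *swept* if its base is contained in a trace of period $k$. A trace is *long* if it contains such a base, and *short* otherwise. Every level-$k$ cell meeting a long trace is swept or adjacent to a swept cell. A short trace has fewer than $2W4^k$ sites and meets at most two cells of level $k$.

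*Step 1: counting swept cells.* Suppose that a cell of $\Gamma$ is swept by the trace of $B$, and that a tracer remains in its base throughout period $k$. We claim that at some time in the period this tracer lies in the span of a hot cluster.

Suppose not. Then each hot cluster contained in $B$ lies strictly on one side of the tracer. A nearest-neighbour jump cannot change this side. A merge cannot change it either, since a cluster with particles on both sides has the tracer in its span. All these clusters are eventually united in $B$, so they all lie on the same side. The trace then misses one endpoint of the base, a contradiction.

By Lemma 3(a), at the time given by the claim the carrier of the tracer is hot, and therefore marked. It keeps the tracer until it is removed or until the next coalescence of that tracer. The first of these two events is counted by $D$ or by $T$.

If the cell is rich, we apply this to one tracer in each of its $R$ intervals. We obtain $R$ distinct events counted by $T+D$, all located in the base and in periods $k$ and $k+1$. Each event is obtained from at most two cells. Thus
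$$\#\{\text{swept cells of }\Gamma\}\le N_{\rm poor}+\frac{2(T+D)}R. \tag{5}$$

*Step 2: covering the contour.* Call a cell of $\Gamma$ a *witness* if it is swept, or is lazy, or contains a merge, or contains the last position of a removed marked particle. We show that every cell of $\Gamma$ is within graph distance $4$ of a witness. A ball of radius $4$ has at most $C_0$ cells, so this and (5) prove the proposition.

Consider a nonempty trace of a cluster $B$. If $B$ is formed by merges during the period, the last of them produces a hot cluster, and so it lies in the trace. Hence one of the following holds:

(i) the trace is long, or it is short and contains a merge of that period;

(ii) the trace is short, and $B$ is a hot cluster throughout the period.

In case (i), every cell of that level meeting the trace is within distance $1$ of a witness.

Take a cell of $\Gamma$ of level $k$. It meets the trace of some $B$, and we may assume case (ii). Then $k\ge1$, and the size of $B$ does not increase during period $k$. So some cluster contained in $B$ had size at least $M$ during period $k-1$.

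It follows that $B$ also has a trace in period $k-1$. Both traces contain the span of $B$ at time $t_{k-1}$. So the earlier trace meets a cell of level $k-1$ within distance $2$ of the original cell. If the earlier trace is in case (i), we are done.

Otherwise $B$ is a cluster throughout period $k-1$, so it has size at least $M$ at time $t_{k-2}$. Therefore some cell of $\Gamma$ of level $k-1$, within distance $3$ of the original cell, makes a selection.

The selected cluster is hot, so its span lies in a trace which meets that cell. If this trace is long, there is a swept cell within distance $1$. If it is short, each selected particle whose walk moves a distance $2W4^{k-1}$ must be removed during the period. Such a particle is marked, and its last position is in the trace. So either the cell is lazy, or there is a witness within distance $1$ of it. ∎

### 4.5 Proof of Theorem 2

Let $\tau$ be a connected set of $N\ge1$ cells containing the root, and put $a=N/(4C_0)$. By Proposition 2 and (2), on $[\Gamma=\tau]$ at least one of the following events occurs:
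$$[T+D\ge Ra/2,\ D\le a],\qquad[N_{\rm poor}\ge a],\qquad[N_{\rm lazy}\ge a],\qquad[J\ge a/(3M)].$$
We choose the constants so that each of them, intersected with $[\Gamma=\tau]$, has probability at most $e^{-7N}$.

- Take $R=30+280C_0$. Then (4) bounds the first event.
- Take $\delta$ with $2\delta^{1/(4C_0)}\le e^{-7}$, and take $W$ from Lemma 6. A union bound over subsets of $\tau$ handles the second event.
- Take $M\ge2$ with $(1-c_W)^M\le\delta$. The same union bound and (3) handle the third event.
- Take $\Lambda=48MC_0(C_1+7)$ and $q_0=\lceil12Me^\Lambda\rceil$. For $q\ge q_0$, Proposition 1 bounds the fourth event.

None of these choices depends on $n$. Summing over $\tau$, we get for $q\ge q_0$ and $N\ge1$
$$\mathbb P\big[|\Gamma|=N\big]\le4e^{-3N}. \tag{6}$$

Let $J_\Gamma$ be the number of merges in $\Gamma$. By (6) and Proposition 1, for $j\ge1$,
$$\mathbb P[J_\Gamma\ge j]\le\sum_{N>j}4e^{-3N}+\sum_{1\le N\le j}e^{(4+C_1)N-\Lambda j/4}\le Ce^{-j}. \tag{7}$$

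Given $t\ge1$, let $n$ be the period containing $t$. The base of the root contains $[0,\sqrt t]\cap\mathbb Z$. Consider a particle in this base at time $t$. If it was cool at time $t_{n-1}$, it is counted by $U_{\rm root}$, the variable $U$ for the set consisting of the root alone. Otherwise it is hot at time $t$, and so it is marked with respect to $\Gamma$.

By Lemma 4, the number of particles in the base is therefore at most $U_{\rm root}+2MJ_\Gamma$. Both terms have exponential tails, uniformly in $n$ and $q\ge q_0$, by Lemma 5 and (7). This proves (1). ∎

## 5 Size of the domains

A *domain* of the annihilating system is a maximal run of consecutive particles of one species. Let $\iota_t$ be the probability that the origin is the rightmost occupied site of a domain at time $t$. The mean number of particles per domain is $\rho_t/\iota_t$. According to [6], it should grow like $t^{1/(2q)}$.

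**Theorem 3.** *There is $C$, depending only on $p$, such that $\rho_t/\iota_t\le C$ for all $q\ge q_0$ and $t\ge1$.*

*Proof.* By Theorem 2, it suffices to show that $\iota_t\ge c/\sqrt t$.

Place $M$ disjoint intervals of length $b\sqrt t$ on each side of the origin, inside a window of length $Cb\sqrt t$. With probability at least $1-(1-\sigma)^{b/3-1}-9/b^2$, a given interval starts with a tracer in its middle third which stays in the interval until time $t$. So we can fix $b$ such that, with probability at least $\frac34$, the window holds $M$ tracers on each side of the origin at time $t$.

If their carriers all belong to one cluster, that cluster is hot and its span contains the origin. The root for the period of $t$ is then hot, which by (6) has probability less than $\frac14$. Hence, with probability at least $\frac12$, the window holds two tracked particles from distinct clusters.

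By Lemma 3(b), their species differ with conditional probability at least $1-2/q\ge\frac12$. Both survive the deletion in Lemma 2(b) with probability $\frac14$. Thus the window contains two species of the annihilating system, and hence the right end of a domain, with probability at least $\frac1{16}$. Translation invariance gives $\iota_t\ge c/\sqrt t$. ∎

## A Postponed proofs

*Proof of Lemma 1.* Fix an interval $I$ of length $L$. Each walk has positive probability of making no jump from or to $I$ before time $t$. The complementary probabilities are summable over the starting site. By independence, $I$ is quiet with positive probability. The walks are ergodic under translations, so quiet translates of $I$ have positive density in both directions. ∎

*Proof of Lemma 3.* A particle can enter the span of another cluster only by jumping to one of its endpoints, which is an occupied site. Then the clusters merge, or the jumping particle is removed, or the only particle at that endpoint is removed. The spans remain disjoint in each case, which gives (a). In particular, contacts occur only between consecutive clusters of positive size.

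For (b), the walks determine the quiet intervals, so we may work in a finite piece of the system. Identify the species with $\mathbb Z/q\mathbb Z$, and list the clusters of positive size from left to right. Let $\lambda_\theta$ be the law on $\mathbb Z/q\mathbb Z$ which gives mass $\theta+(1-\theta)/q$ to $0$ and mass $(1-\theta)/q$ to each other value.

We claim that the differences between the species of consecutive clusters are conditionally independent, and that each has a law $\lambda_\theta$ with $|\theta|\le1/(q-1)$. Initially this holds with $\theta=0$. It is preserved by each possible change:

- A merge conditions one difference to be zero, and deletes it from the list.
- Any other contact conditions one difference to be nonzero, which sets $\theta=-1/(q-1)$.
- When a cluster loses its last particle, the two differences next to it are added, and $\lambda_\theta*\lambda_{\theta'}=\lambda_{\theta\theta'}$. At either end of the list, one difference is simply deleted.

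By the same convolution identity, the difference between any two distinct clusters has a law of this form. It is zero with probability $(1+(q-1)\theta)/q\le2/q$. ∎

*Proof of Lemma 5.* Let $S$ be the set of level-$k$ cells of $\tau$, assumed nonempty. It suffices to prove that
$$\mathbb E\big[e^{U_k}\,\big|\,\mathcal F_{t_{k-2}}\big]\le e^{C|S|},\qquad C=C(M,W). \tag{8}$$
Indeed, $U_k$ is $\mathcal F_{t_k}$-measurable. So we can multiply (8) over even $k$ and over odd $k$ separately, and apply the Cauchy–Schwarz inequality.

Put $\ell=4^k$. Let $\phi(x)=e^{-d(x)/\ell}$, where $d(x)$ is the distance from $x$ to the bases of $S$. Then $\sum_x\phi(x)\le CW\ell|S|$. If $X$ is the maximal displacement of a walk during a time at most $\ell^2$, then $\mathbb E\,e^{2X/\ell}$ is bounded by an absolute constant. In particular, a walk from $x$ visits the bases of $S$ during period $k$ with probability at most $C\phi(x)$.

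For $u\in[t_{k-2},t_{k-1}]$, call a particle *light at time $u$* if it is present and no cluster contained in its cluster had size at least $M$ during $[t_{k-2},u]$. Let $Z_u$ be the sum of $\phi$ over the positions of these particles. Since each site holds fewer than $M$ of them,
$$Z_u\le M\sum_x\phi(x). \tag{9}$$
The light particles at time $t_{k-1}$ are exactly the cool ones. By independence of the walks, there is an absolute constant $\lambda_0$ such that
$$\mathbb E\big[e^{U_k}\,\big|\,\mathcal F_{t_{k-1}}\big]\le e^{\lambda_0Z_{t_{k-1}}}. \tag{10}$$
For $k=0$, inequalities (9) and (10) give (8). Assume from now on that $k\ge1$.

We claim that there is $\gamma=\gamma(M)\le\frac15$ such that, for $\lambda\le\lambda_0$, $\Delta\le\gamma^2\ell^2$ and $[u,u+\Delta]\subseteq[t_{k-2},t_{k-1}]$,
$$\mathbb E\big[e^{\lambda Z_{u+\Delta}}\,\big|\,\mathcal F_u\big]\le\exp\Big(\frac\lambda4Z_u+\frac{C\lambda|S|\ell}{\sqrt\Delta}\Big). \tag{11}$$

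To prove it, divide $\mathbb Z$ into intervals $I$ of $\lceil\gamma\sqrt\Delta\rceil$ sites, and let $\phi_I=\min_I\phi$. In each interval, arrange the particles that are light at time $u$ into groups of $G=40M$, with fewer than $G$ left over. Only these particles can be light at time $u+\Delta$.

Call a group *good* if, during $[u,u+\Delta]$, every two of its walks meet and none moves farther than $\ell$. Two walks at distance $r$ fail to meet with probability at most $Cr/\sqrt\Delta$. So a group fails to be good with probability at most $CG^2\gamma$.

The surviving particles of a good group all belong to one cluster. Hence fewer than $M$ of them are light at time $u+\Delta$. Define $Y=e^2M\phi_I$ if the group is good. Otherwise let $Y$ be the sum of $\phi$ over the endpoints of its $G$ walks. Then $Y$ bounds the contribution of the group to $Z_{u+\Delta}$, and it depends only on the walks of the group.

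The sum over endpoints is at most $G$, and its $L^2$ norm is at most $CG\phi_I$. So, for small $\gamma$,
$$\mathbb E\big[e^{\lambda Y}\,\big|\,\mathcal F_u\big]\le e^{\lambda e^2M\phi_I}+C\lambda e^{\lambda_0G}G^2\sqrt\gamma\,\phi_I\le e^{\lambda(e^2M+1)\phi_I}\le e^{\lambda G\phi_I/4}.$$
Note that $G\phi_I$ is at most the contribution of the group to $Z_u$.

Each leftover particle contributes a factor at most $e^{C\lambda\phi_I}$, and $\sum_I\phi_I\le CW\ell|S|/(\gamma\sqrt\Delta)$. The walks are conditionally independent, so multiplying these bounds gives (11).

Now apply (11) repeatedly, going backwards from time $t_{k-1}$. At step $j=0,1,2,\dots$ use
$$\lambda_j=4^{-j}\lambda_0\qquad\text{and}\qquad\Delta_j=4^{-j}\gamma^2\ell^2.$$
The total time used is at most $\frac43\gamma^2\ell^2\le t_{k-1}-t_{k-2}$. The sum $\sum_j\lambda_j\ell/\sqrt{\Delta_j}$ equals $2\lambda_0/\gamma$, and the remaining term $\lambda_jZ$ tends to zero by (9). Therefore
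$$\mathbb E\big[e^{\lambda_0Z_{t_{k-1}}}\,\big|\,\mathcal F_{t_{k-2}}\big]\le e^{C|S|}.$$
Together with (10), this proves (8). ∎

*Proof of Lemma 6.* By Lemma 2(a), we may construct the tracers from independent Poisson arrows on the oriented edges of $\mathbb Z$. Fix an integer $w$. A *segment of level $k$* is an interval $[iw4^k,(i+1)w4^k)$. It is *void* if it holds no tracer at time $t_{k-1}$.

We first show that, for large $w$, every finite set $V$ of segments satisfies
$$\mathbb P[\text{all segments of }V\text{ are void}]\le2^{-6|V|}. \tag{12}$$

Call a segment of level $k$ *faulty* if it is not void and its leftmost tracer moves a distance $w4^k$ during period $k$. Void segments of level $0$ are also called faulty. Given the preceding periods, a segment is faulty with probability at most $(1-\sigma)^w+w^{-2}$. These events are conditionally independent for segments of one level whose indices are congruent modulo $3$. Hence any $m$ given segments are all faulty with probability at most $\beta^m$, where
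$$\beta=\big((1-\sigma)^w+w^{-2}\big)^{1/3}.$$

A segment of level $k+1$ consists of four segments of level $k$. Call the two middle ones its *children*. If it is void, each child is void or faulty.

Suppose all segments of $V$ are void. Let $\bar V$ be the smallest set which contains $V$ and also contains the children of each of its void segments of positive level. Call the other segments of $\bar V$ *leaves*. All leaves are faulty. They make up at least half of $\bar V$, since distinct segments have distinct children.

Exploring $\bar V$ in a fixed order, and recording whether each segment is a leaf, shows that there are at most $2^m$ possibilities with $|\bar V|=m$. The probability in (12) is thus at most $\sum_{m\ge|V|}2^m\beta^{m/2}$. This proves (12) for large $w$, which we now fix.

Take $W=5wg$ with $g$ a large integer. The base of a cell splits into $g$ blocks of five consecutive segments. A block is *ready* if its second and fourth segments are not void. A ready block of level $k$ is *successful* if the leftmost tracers of these two segments remain in the block until time $t_{k+1}$ and coalesce during period $k+1$. A cell with $R$ successful blocks is rich.

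Given the tracers at time $t_{k-1}$, ready blocks are successful independently. Each has success probability at least some $c(w)>0$, uniformly in $k$ and in the positions of the tracers. This follows from the invariance principle for large $k$, and from positivity for the remaining values.

A poor cell is therefore of one of two kinds. In the first, at least $g/2$ of its $2g$ second and fourth segments are void. In the second, it has at least $g/2$ ready blocks but fewer than $R$ successful ones. Given the tracers at time $t_{k-1}$, the second alternative has probability at most some $\delta_g$, with $\delta_g\to0$ as $g\to\infty$.

Suppose all cells of $S$ are poor. Then either at least half of them are of the first kind, or at least a quarter are of the second kind and have levels of equal parity. We use (12) in the first case and successive conditioning in the second. This gives
$$\mathbb P[\text{all cells of }S\text{ are poor}]\le2^{|S|}\big(2^{2g}\,2^{-3g}\big)^{|S|/2}+2^{|S|}\delta_g^{|S|/4}.$$
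For large $g$, the right-hand side is at most $\delta^{|S|}$ for every nonempty $S$. ∎
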